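\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\sG}{\mathsf G}
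\newcommand{\sT}{\mathsf T}

\title[Multiplicities of symmetric pairs]{Bounded multiplicities of $p$-adic symmetric pairs in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bG$ be a connected reductive group of rank at most $r$ over a finite extension $F$ of $\Q_p$, and let $H\subseteq G=\bG(F)$ be the fixed group of an involution. We bound the multiplicities of irreducible representations in $C^\infty(G/H)$ in terms of $r$ and $[F:\Q_p]$. Nothing is assumed about $p$ or about the ramification of $\bG$. For $p>r+1$ the bound depends on $r$ alone, while for $p=2$ a dependence on the degree is unavoidable.

It follows that a single bound holds at all finite places of a number field. These results settle two problems raised by Dagan. The proof for small primes uses no construction of supercuspidal representations.
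\end{abstract}

\maketitle

\section{Introduction}

We prove the following two theorems. Throughout, ``rank'' means absolute rank.

\begin{introtheorem}[see \S\ref{ss:global}]\label{thm:A}
Given $d$ and $r$, there is a constant $C(d,r)$ with the following property. Let $\bG$ be a connected reductive group of rank at most $r$ over a number field $k$ of degree at most $d$, and let $\theta$ be a $k$-involution of $\bG$. Then, at \emph{every} finite place $v$, every irreducible smooth representation $\pi$ of $\bG(k_v)$ satisfies
\[
\dim\Hom_{\bG(k_v)}\bigl(\pi,C^\infty(\bG(k_v)/\bG(k_v)^\theta)\bigr)\le C(d,r).
\]
\end{introtheorem}

\begin{introtheorem}[see \S\ref{ss:local}]\label{thm:B}
Let $\bG$ be a connected reductive group of rank at most $r$ over a finite extension $F$ of $\Q_p$. Let $\theta$ be an $F$-involution of $\bG$, and put $G=\bG(F)$ and $H=G^\theta$. For every irreducible smooth representation $\pi$ of $G$ and every unramified character $\chi$ of $H$,
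\[
\dim\Hom_G\bigl(\pi,C^\infty(G/H,\chi)\bigr)\le C,
\]
where $C$ can be chosen as follows.
\begin{enumerate}
\item[(i)] In all cases, $C$ depends only on $r$ and $[F:\Q_p]$.
\item[(ii)] If $p>r+1$, then $C$ depends only on $r$. More generally, this is so under the condition
\begin{equation}\tag{T}\label{T}
p\ne2,\quad \bG\text{ splits over a tame extension},\quad p\nmid|W|,
\end{equation}
where $W$ is the absolute Weyl group of $\bG$.
\end{enumerate}
\end{introtheorem}

Part (ii) does not extend to $p=2$: the multiplicity $2^{[F:\Q_2]+2}$ occurs already for $\mathrm{SL}_2$ (Example~\ref{ex:dyadic}).

The main work lies in part (i). For small $p$ no exhaustive construction of supercuspidal representations is known in general. We replace it by a coarse version of the theory of types, in which errors of bounded index are allowed. One consequence of that theory makes no reference to involutions.

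\begin{proposition}\label{prop:intro}
Let $G$ be a connected reductive group over a $p$-adic field. There is a constant $D$ such that every irreducible smooth representation of $G$ contains a character of some compact open subgroup with multiplicity at least $1$ and at most $D$.
\end{proposition}

\subsection{Background and motivation}

Delorme \cite{Del} proved that $p$-adic symmetric spaces have finite multiplicities. Sakellaridis and Venkatesh \cite{SV} proved finiteness for wavefront spherical varieties of split groups. The bounds that come out of these arguments grow with the depth of $\pi$. Uniform bounds are known for spherical spaces over Archimedean fields \cite{KO} and over finite fields \cite{AA1,She}. Aizenbud and Avni conjectured a $p$-adic analogue, and they obtained uniform bounds for symmetric pairs of compact $p$-adic groups \cite{AA2}.

The closest earlier work is that of Dagan \cite{Dag}. It proves Theorem~\ref{thm:B} for $p>r+1$, with a constant depending on $r$ and on the residue degree of $F$. It deduces Theorem~\ref{thm:A} for places of sufficiently large residue characteristic. Two problems are raised in \cite[\S1.3]{Dag}: to remove the residue degree, and to treat the remaining places. Parts (ii) and (i) of Theorem~\ref{thm:B} solve them, in that order. For small $p$ we know of no earlier general bound that is uniform in $\pi$, even with $F$ and $\bG$ fixed.

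Glazer, Lapid, Mao and Shusterman \cite{GLMS} recently freed a different uniformity statement, on the supports of matrix coefficients, from its dependence on types. Their method rests on Howe's conjecture and motivic integration, and it is not used here.

\subsection{Overview of the method}

For part (i), fix $(\bG,\theta)$ and suppose that the multiplicities are unbounded along a sequence $\pi_n$. There are three steps.
\begin{enumerate}
\item Along a subsequence, $\pi_n$ contains a character $\psi_n$ of a compact open subgroup $J_n$. The character comes from a large central element in the Lie algebra of a fixed twisted Levi subgroup $M$, and the $M$-part of $J_n$ does not depend on $n$.
\item The intertwining of $\psi_n$ is controlled by $M$. As a result, the $\psi_n$-eigenspace of $\pi_n$ has bounded dimension.
\item An $H$-equivariant functional is determined by its restrictions to boundedly many such eigenspaces.
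\end{enumerate}

The first step uses Howe's Kirillov theory \cite{Howe}. It is modelled on the minimal $K$-type argument of Moy and Prasad \cite{MP} and on the descents of Kim \cite{Kim} and Fintzen \cite{Fin}. We stop the descent at bounded depth instead of depth zero, and this is why tameness is not needed. The second step combines an intertwining computation in the style of Adler \cite{Adl} and Yu \cite{Yu} with Bernstein's proof of uniform admissibility \cite{Ber}. The third uses the polar decomposition of \cite{BO,DS} and a twisted form of the wavefront argument found in \cite{KT,Del,SV}.

Part (ii) follows the plan of \cite{Dag}: apply the Mackey decompositions of \cite{Off,HM} and count the terms by cohomology. The residue degree enters \cite{Dag} through estimates for abstract finite groups. We keep the algebraic structure of the finite groups and use Lang's theorem and Deligne--Lusztig theory instead.

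\subsection{Possible extensions}

We do not know whether the dependence on $[F:\Q_p]$ is needed when $p$ is odd and \eqref{T} fails. The proof of part (i) gives no explicit constant. Characters $\chi$ of unbounded ramification, and spherical subgroups that are not symmetric, are not treated.

\subsection{Structure of the paper}
\begin{itemize}
\item \S\ref{s:prelim} contains notation and standard facts.
\item \S\ref{s:exist} carries out the first step above, and \S\ref{s:fixed} the other two.
\item \S\ref{s:tame} treats groups satisfying \eqref{T}, independently of \S\S\ref{s:exist}--\ref{s:fixed}.
\item \S\ref{s:main} proves the results stated in this introduction.
\end{itemize}

\section{Preliminaries and Notation}\label{s:prelim}

\subsection{Symmetric pairs}

Bold letters denote algebraic groups over $F$, and ordinary letters denote their $F$-points. An \emph{involution} is an $F$-automorphism $\theta$ with $\theta^2=1$; the identity is allowed. Put $\widetilde\bG=\bG\rtimes\Z/2$, where the generator acts by $\theta$ and is also denoted by $\theta$. For $g\in G$ put $\theta_g=g\theta g^{-1}\in\widetilde G$. Its fixed group in $G$ is $gHg^{-1}$. A \emph{twisted Levi subgroup} is the centralizer of an $F$-torus of $\bG$.

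Representations are smooth and complex. A character is \emph{unramified} if it is trivial on all compact subgroups. Frobenius reciprocity identifies the multiplicity in Theorem~\ref{thm:B} with
\[
m(\pi,\chi)=\dim\Hom_H(\pi,\chi).
\]

\begin{lemma}\label{lem:finite}
Fix a $p$-adic field $F$ and an integer $r$.
\begin{enumerate}
\item[(a)] If $\mathbf N$ is a linear algebraic $F$-group, the elements $x\in\mathbf N(F)$ with $x^2=1$ form finitely many $\mathbf N^\circ(F)$-conjugacy classes.
\item[(b)] Up to isomorphism, there are finitely many based root data of rank at most $r$ equipped with a finite group $\Gamma$ of automorphisms.
\item[(c)] Up to isomorphism, there are finitely many pairs $(\bG,\theta)$ over $F$ of rank at most $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In characteristic zero $H^1(\Z/2,\operatorname{Lie}\mathbf N)=0$. Hence each geometric class is open in the variety $x^2=1$, and there are finitely many of them. Each contains finitely many rational classes, by the finiteness of Galois cohomology over $F$ \cite[III, \S4]{Ser}.

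(b) By the Jordan--Zassenhaus theorem, $\mathrm{GL}_n(\Z)$ has finitely many conjugacy classes of finite subgroups. Apply this to $W\rtimes\Gamma$, and note that a reflection determines its root up to a sign and a factor of $2$.

(c) The group $\operatorname{Gal}(\overline F/F)\times\Z/2$ acts on the based root datum of $\bG$. There are finitely many possible actions, by (b) and because $F$ has finitely many extensions of each degree. Given the action, $\bG$ is one of finitely many inner twists of a quasi-split group \cite[III, \S4]{Ser}. Now apply (a) to the linear algebraic group of those automorphisms of $\bG$ that act on the based root datum through the given $\Z/2$.
\end{proof}

\subsection{Group cohomology}

Let $\theta$ be an involution of a group $B$. A \emph{cocycle} is an element $x$ with $x\theta(x)=1$, and $H^1(\theta,B)$ is the set of cocycles modulo $x\sim bx\theta(b)^{-1}$. Let $B'$ be a $\theta$-stable normal subgroup and let $x$ be a cocycle. The map $y\mapsto yx$ induces a bijection
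\begin{equation}\label{eq:twist}
H^1(\Int(x)\theta,B')\ \cong\ \{\text{cocycles in }B'x\}/B'.
\end{equation}
Consequently
\begin{equation}\label{eq:devissage}
|H^1(\theta,B)|\le|H^1(\theta,B/B')|\cdot\max_x|H^1(\Int(x)\theta,B')|.
\end{equation}
If $B$ is abelian, then $H^1(\theta,B)$ is a subquotient of $B$ killed by $2$. It has at most $2^r$ elements if $B$ is generated by $r$ elements. If $B$ is pro-$p$ with $p$ odd, then $H^1(\theta,B)$ is trivial, since a cocycle equals $y\theta(y)^{-1}$ with $y$ its unique square root.

Finally, for any subgroup $B\subseteq G$, the twisted $B$-conjugacy class of the cocycle $g\theta(g)^{-1}$ determines the double coset $BgH$.

\subsection{Lie lattices}\label{ss:lie}

From here to the end of \S\ref{s:fixed} we fix $(\bG,\theta)$ and take $F=\Q_p$. By restriction of scalars, this loses no generality.

Let $\fg\supseteq\fh$ be the Lie algebras of $G\supseteq H$, and write $gX$ for the adjoint action. Fix a faithful matrix representation of $\widetilde\bG$, a non-degenerate $\widetilde\bG$-invariant symmetric form $\langle\,,\rangle$ on $\fg$, and a character $\psi$ of $\Q_p$ with kernel $\Z_p$. For a lattice $L$ in a non-degenerate subspace of $\fg$, let $L^*$ be the dual lattice in that subspace.

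Call a $\Z_p$-submodule $L\subseteq\fg$ \emph{small} if $[L,L]\subseteq p^2L$ and some $G$-conjugate of $L$ lies in $p^2\Mat(\Z_p)$. We use the following standard facts \cite[Chapters 4, 6 and 9]{DDMS}. For small $L$, the exponential maps $L$ bijectively onto a pro-$p$ subgroup of $G$ and preserves Haar measure. Thus
\begin{equation}\label{eq:index}
[\exp L:\exp L']=[L:L']
\end{equation}
for small $L'\subseteq L$ of finite index. The terms of degree $n$ in the Hausdorff series have coefficients in $p^{1-n}\Z_p$, so
\[
\log(\exp X\exp Y)\in X+Y+p^{-1}[L,L]\qquad(X,Y\in L).
\]
Applying \eqref{eq:index} to $L_1\cap L_2\subseteq L_1$ and to $L_2\subseteq L$ gives
\begin{equation}\label{eq:factor}
L=L_1+L_2\ \Longrightarrow\ \exp L=\exp L_1\cdot\exp L_2
\end{equation}
whenever $L,L_1,L_2$ are small and $L_2$ has finite index in $L$.

Let $L$ be a small lattice of full rank and let $\lambda\in\fg$. Call $(L,\lambda)$ \emph{isotropic} if $\langle\lambda,[L,L]\rangle\subseteq p\Z_p$. In that case
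\[
\psi_\lambda(\exp X)=\psi(\langle\lambda,X\rangle)
\]
is a character of $\exp L$. Both the condition and the character depend only on $\lambda+L^*$. Write $\pi^{L,\lambda}$ for the $\psi_\lambda$-eigenspace in $\pi$. We say that $(L,\lambda)$ \emph{occurs} in $\pi$ if it is isotropic and $\pi^{L,\lambda}\ne0$. We have $\pi(g)\pi^{L,\lambda}=\pi^{gL,g\lambda}$, and $\pi^{L,\lambda}\subseteq\pi^{L',\lambda}$ for small lattices $L'\subseteq L$.

\begin{lemma}\label{lem:extend}
Let $L'\subseteq L$ be small lattices with $[L,L]\subseteq p^2L'$, and let $(L,\lambda)$ be isotropic. If $(L',\lambda)$ occurs in $\pi$, then so does $(L,\lambda+X)$ for some $X\in L'^*$.
\end{lemma}

\begin{proof}
The pairs $(L,\lambda+X)$ with $X\in L'^*/L^*$ are isotropic. They give $[L:L']$ distinct extensions of $\psi_\lambda|_{\exp L'}$ to $\exp L$. By \eqref{eq:index}, their sum is the whole induced representation. Apply Frobenius reciprocity.
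\end{proof}

\begin{lemma}\label{lem:linear}
Let $L\subseteq\fg$ be a lattice, and let $Z\in\fg\cap p^2\Mat(\Z_p)$ satisfy $[Z,L]\subseteq p^tL$ with $t\ge2$. Then $[Z,L^*]\subseteq p^tL^*$, and $\exp Z$ stabilizes $L$. If $X\in\fg$ and $[Z,X]\in p^sL^*$, then
\[
(\exp Z)X\in X+[Z,X]+p^{s+t-1}L^*.
\]
\end{lemma}

\begin{proof}
The first claim follows from the invariance of the form. For the others, expand $\exp(\ad Z)$ and use $1/n!\in p^{1-n}\Z_p$ for $n\geq 1$.
\end{proof}

\section{Characters of Compact Open Subgroups}\label{s:exist}

\subsection{Lattices attached to a twisted Levi subgroup}\label{ss:lattices}

Let $\bM$ be a twisted Levi subgroup, $\fm$ its Lie algebra and $\fz$ the center of $\fm$. Group the weights of $\fz$ on $\fg\otimes\overline\Q_p$ into orbits $i$ under the Galois group and $\pm1$. This gives an orthogonal $M$-stable decomposition $\fg=\bigoplus_i\fg_i$, with $\fg_0=\fm$.

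Let $A$ be a maximal split torus of $M$, and let $K$ be the parahoric subgroup of a special vertex in its apartment. By Bruhat--Tits theory \cite{KP}, $M=KZ_M(A)K$. Moreover, $K$ is the group of $\Z_p$-points of a smooth affine model of $\bM$ in which $A$ extends to a split torus. Each $\fg_i$ contains a lattice $\Lambda_i$ stable under this model \cite[I.10.4]{Jan}. Thus $\Lambda_i$ is $K$-stable and \emph{$A$-graded}, meaning that it is the sum of its intersections with the weight spaces of $A$. After scaling, $\Lambda=\bigoplus_i\Lambda_i$ is small and lies in $p^2\Mat(\Z_p)$. We fix these choices for each $\bM$.

Call $\lambda\in\fz$ \emph{regular} if no non-zero weight vanishes on it. For such $\lambda$ and $i\ne0$, the number $|\alpha(\lambda)|$ is the same for all $\alpha\in i$. Define
\[
f_i(\lambda)=\bigl\lceil\tfrac12\log_p|\alpha(\lambda)|\bigr\rceil,\qquad e(\lambda)=\min_{i\ne0}f_i(\lambda),
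\]
\[
Q_\lambda=\bigoplus_{i\ne0}p^{f_i(\lambda)}\Lambda_i,\qquad L_\lambda(b,c)=p^b\Lambda_0\oplus p^cQ_\lambda\quad(b,c\in\Z).
\]
If $\bM=\bG$, then $e(\lambda)=\infty$ and $Q_\lambda=0$. We drop $\lambda$ from the notation when it is clear.

Let $i,j,k\ne0$. If $[\fg_i,\fg_j]$ has a non-zero component in $\fg_k$, then $f_k\le\max(f_i,f_j)$ by the ultrametric inequality. Hence $[Q,Q]\subseteq p^{2e}\Lambda_0\oplus p^eQ$. Since also $[\Lambda_0,Q]\subseteq Q$, we get
\begin{equation}\label{eq:bracket}
[L(b,c),L(b,c)]\subseteq L\bigl(\min(2b,2c+2e),\ \min(b+c,2c+e)\bigr).
\end{equation}
In a fixed basis of $\fg_i\otimes\overline\Q_p$, the operator $p^{2f_i}\ad\lambda$ is diagonal, and its entries have absolute value in $(p^{-2},1]$. So there is an integer $\delta\ge0$, independent of $\lambda$, such that
\begin{equation}\label{eq:ad}
p^\delta Q^*\subseteq[\lambda,Q]\subseteq p^{-\delta}Q^*.
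\end{equation}
By \eqref{eq:bracket} and \eqref{eq:ad}, the pair $(L(b,c),\lambda)$ is isotropic whenever $c\ge\delta+2$ and $2\le b\le2e$.

\subsection{Existence}

\begin{proposition}\label{prop:exist}
Let $(\pi_n)$ be a sequence of non-zero representations of $G$. After passing to a subsequence, one can find
\begin{itemize}
\item a twisted Levi subgroup $\bM$ and integers $b\ge2$ and $c\ge\delta+2$;
\item regular elements $\lambda_n\in\fz$ with $e(\lambda_n)\to\infty$;
\end{itemize}
such that $(L_{\lambda_n}(b,c),\lambda_n)$ occurs in $\pi_n$ for all $n$.
\end{proposition}

The proof conjugates by elements of $M$, which distorts $Q$. The next lemma undoes the distortion.

\begin{lemma}\label{lem:enlarge}
Fix $\bM$ and integers $c'\ge c\ge\delta+2$ and $k\ge0$. Suppose that $b$ and $2e(\lambda)-b$ are large enough in terms of these data, and let $Y\in p^{-b-k}\Lambda_0^*$. If $(L(b,c'),\lambda+Y)$ occurs in $\pi$, then so does $(L(b,c),\lambda+Y)$.
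\end{lemma}

\begin{proof}
Put $L^-=L(b,c')$, $L=L(b,c)$, $L^+=L(b,-c'-\delta)$ and $s=k+c'-c$. By \eqref{eq:bracket} and the hypothesis, $L^+\subseteq\Lambda$ and $[L^+,L^+]\subseteq p^{s+2}L^-$. In particular, $(L,\lambda+Y)$ is isotropic.

By Lemma~\ref{lem:extend}, $(L,\lambda+Y+X)$ occurs for some $X\in(L^-)^*$. The $\fm$-component of $X$ lies in $L^*$, so we may take $X\in p^{-c'}Q^*$. By \eqref{eq:ad}, there is $Z\in L^+$ with $[Z,\lambda]=-X$. We have $X,Y\in p^{-s}L^*$ and $[Z,L]\subseteq p^{s+2}L$. By Lemma~\ref{lem:linear}, $\exp Z$ stabilizes $L$ and carries $\lambda+Y+X$ into $\lambda+Y+L^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
Say that $\bM$ is \emph{attained} if, along some subsequence, there are regular $\lambda_n\in\fz$, integers $b_n\ge2$ and a constant $c\ge\delta+2$ such that
\[
2e(\lambda_n)-b_n\to\infty\quad\text{and}\quad(L_{\lambda_n}(b_n,c),\lambda_n)\text{ occurs in }\pi_n.
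\]
By smoothness, $\bG$ is attained with $\lambda_n=0$. Choose an attained $\bM$ of least dimension, together with such data. For each $n$, keep $c$ and the numbers $f_i(\lambda_n)$ fixed, and choose $(\lambda_n,b_n)$ so that $b_n\ge2$ is as small as possible. Write $L_n=L_{\lambda_n}$.

If $b_n$ is constant along a subsequence, we are done. We assume $b_n\to\infty$ and derive a contradiction.

\smallskip
\textbf{Step 1: A semisimple leading term.}
For $k\ge0$, let $\Sigma_k$ be the set of $Y\in\fm$ such that
\[
(L_n(b_n-k,c),\ \lambda_n+p^{-b_n}Y)
\]
occurs in $\pi_n$ for infinitely many $n$. For fixed $k$ and $Y$, this pair is isotropic for large $n$, by \eqref{eq:bracket}. The sets $\Sigma_k$ decrease with $k$. Each is a union of cosets of $p^k\Lambda_0^*$, and hence is closed.

Apply Lemma~\ref{lem:extend} to $L_n(b_n,c)\subseteq L_n(b_n-k,c)$. Since $\Lambda_0^*/p^k\Lambda_0^*$ is finite, $\Sigma_k$ meets $\Lambda_0^*$. By compactness, the closed set $\Sigma=\bigcap_k\Sigma_k$ is non-empty.

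We claim that $\Sigma$ is $M$-stable. Let $Y\in\Sigma$ and $g\in M$, and choose $t\ge0$ with $g\Lambda\supseteq p^t\Lambda$. Then $gL_n(b_n-k-t,c)\supseteq L_n(b_n-k,c+t)$. As $Y\in\Sigma_{k+t}$ and $g\lambda_n=\lambda_n$, the pair
\[
(L_n(b_n-k,c+t),\ \lambda_n+p^{-b_n}gY)
\]
occurs in $\pi_n$ infinitely often. Lemma~\ref{lem:enlarge} gives $gY\in\Sigma_k$ for every $k$, which proves the claim.

By the Jacobson--Morozov theorem, the closure of the $M$-orbit of $Y$ contains the semisimple part of $Y$. So $\Sigma$ contains a semisimple element $S$. Put $\mu_n=\lambda_n+p^{-b_n}S$.

Suppose $S\in\fz$. Since $2e(\lambda_n)-b_n\to\infty$, for large $n$ the element $\mu_n$ is regular and $f_i(\mu_n)=f_i(\lambda_n)$ for all $i$. Then $S\in\Sigma_1$ contradicts the minimality of $b_n$. Therefore $\bM'=Z_{\bM}(S)$ is a twisted Levi subgroup of smaller dimension. We will show that it is attained. Primes denote the objects attached to $\bM'$.

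\smallskip
\textbf{Step 2: Moving the error term into $\fm'$.}
Since $S\in\Sigma$, we may pass to a subsequence and find integers $k_n\to\infty$, with $k_n\le b_n/3$, such that $(L_n(b_n-k_n,c),\mu_n)$ occurs in $\pi_n$. Put $h_n=\lceil b_n/2\rceil+t$, where $t$ is a large constant. By \eqref{eq:bracket}, for large $n$ the pair $(L_n(h_n,c),\mu_n)$ is isotropic, and Lemma~\ref{lem:extend} applies to $L_n(b_n-k_n,c)\subseteq L_n(h_n,c)$. Thus
\begin{equation}\label{eq:half}
(L_n(h_n,c),\ \lambda_n+p^{-b_n}Y_n)\text{ occurs in }\pi_n
\end{equation}
for some $Y_n\in S+p^{k_n}\Lambda_0^*$. In particular, $Y_n\to S$.

The action map $M\times\fm'\to\fm$ is submersive at $(1,S)$, because $\fm=[\fm,S]\oplus\fm'$. So there are $g_n\to1$ in $M$ with $g_nY_n\in\fm'$ for large $n$. Eventually $g_n$ stabilizes every $\Lambda_i$. Replacing $Y_n$ by $g_nY_n$, we may assume that \eqref{eq:half} holds with $Y_n\in\fm'$ and $Y_n\to S$.

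\smallskip
\textbf{Step 3: Comparing the lattices.}
We have $\fz\subseteq\fz'$ and $S\in\fz'$, so $\mu_n\in\fz'$. Each $\fg'_j$ lies in a single $\fg_i$. For large $n$ and $j\ne0$,
\[
f'_j(\mu_n)=
\begin{cases}
f_i(\lambda_n)&\text{if }\fg'_j\subseteq\fg_i\text{ with }i\ne0,\\
b_n/2+O(1)&\text{if }\fg'_j\subseteq\fm.
\end{cases}
\]
Indeed, in the first case $\lambda_n$ dominates. In the second, the weights in $j$ vanish on $\lambda_n$ but not on $S$. Hence $\mu_n$ is regular for $\bM'$, and $2e'(\mu_n)=b_n+O(1)$.

Choose integers $k'_n\to\infty$ with $k'_n\le b_n/3$ and $Y_n-S\in p^{k'_n}(\Lambda'_0)^*$, and put $b'_n=b_n-k'_n$. Then $2e'(\mu_n)-b'_n\to\infty$ and $b'_n-h_n\to\infty$. For a large constant $c'$ and all large $n$, we therefore have
\[
L'_{\mu_n}(b'_n,c')\subseteq L_n(h_n,c),\qquad p^{-b_n}(Y_n-S)\in L'_{\mu_n}(b'_n,c')^*.
\]
By \eqref{eq:half}, $(L'_{\mu_n}(b'_n,c'),\mu_n)$ occurs in $\pi_n$. So $\bM'$ is attained, contrary to the choice of $\bM$.
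\end{proof}

\section{Multiplicity Bounds for a Fixed Pair}\label{s:fixed}

In this section we fix $\bM$ and integers
\begin{equation}\label{eq:bc}
c\ge\delta+2,\qquad b\ge2c+\delta+2.
\end{equation}
The element $\lambda\in\fz$ is regular, and $e(\lambda)$ is large enough in terms of $(\bG,\theta,\bM,b,c)$. \emph{Constants may depend on these five data, but not on $\lambda$, $\pi$ or $\chi$.} Put $L=L_\lambda(b,c)$ and $J=\exp L$.

\subsection{Descent to $M$}

\begin{lemma}\label{lem:conj}
There is a compact group $U\supseteq J$, with $[U:J]$ bounded by a constant, that stabilizes $L$ and $\lambda+L^*$. Every element of $\lambda+L^*$ is $U$-conjugate to an element of $\lambda+p^{-b}\Lambda_0^*$.
\end{lemma}

\begin{proof}
Let $L^\sharp=p^b\Lambda_0\oplus\{Z\in\fm^\perp:[Z,\lambda]\in p^{-c}Q^*\}$. Then $[L^\sharp,\lambda]=L^*\cap\fm^\perp$, and $L\subseteq L^\sharp\subseteq L(b,-c-\delta)$ by \eqref{eq:ad}. Since $e$ is large, \eqref{eq:bracket} and \eqref{eq:bc} give $L^\sharp\subseteq\Lambda$ and $[L^\sharp,L^\sharp]\subseteq p^2L$. Put $U=\exp L^\sharp$. Its index over $J$ is bounded by \eqref{eq:index}.

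Let $j\ge0$, $Z\in p^jL^\sharp$ and $X\in\lambda+L^*$. By Lemma~\ref{lem:linear}, $\exp Z$ stabilizes $L$, and
\[
(\exp Z)X\in X+[Z,\lambda]+p^{j+1}L^*.
\]
Taking $j=0$ shows that $U$ stabilizes $\lambda+L^*$. If the $\fm^\perp$-component of $X$ lies in $p^jL^*$, then a suitable $Z$ moves that component into $p^{j+1}L^*$. Iterate, and use the compactness of $U$.
\end{proof}

\begin{lemma}\label{lem:rigid}
There is a bounded set $B\subseteq\fz$, independent of $\lambda$, with the following property. Suppose that
\[
\tau(\lambda+Y_1)=\epsilon(\lambda+Y_2),\qquad\tau\in\widetilde G,\quad\epsilon=\pm1,\quad Y_1,Y_2\in p^{-b}\Lambda_0^*.
\]
Then $\tau$ normalizes $\bM$, and $\tau\lambda-\epsilon\lambda\in B$. If $\tau\in G$ and $\epsilon=1$, then $\tau\in M$.
\end{lemma}

\begin{proof}
The eigenvalues of $\ad Y_1$ and $\ad Y_2$ have absolute value at most a constant $R$. Since $e$ is large, $\fm$ is the sum of the generalized eigenspaces of $\ad(\lambda+Y_1)$ for eigenvalues of absolute value at most $R$. The same holds for $Y_2$. So $\tau\fm=\fm$.

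The normalizer of $\bM$ in $\widetilde G$ acts on $\fz$ through a finite group. Projecting the given equation to $\fz$ along $[\fm,\fm]$ therefore bounds $\tau\lambda-\epsilon\lambda$.

Now let $\tau\in G$ and $\epsilon=1$. Let $\bar\lambda$ be the average of $\lambda$ over the group generated by $\tau|_\fz$. Then $\bar\lambda-\lambda$ is bounded, so $\bar\lambda$ is regular. The centralizer in $\bG$ of a semisimple element of $\fg$ is connected, since the characteristic is zero. Hence the centralizer of $\bar\lambda$ is $\bM$, and it contains $\tau$.
\end{proof}

\subsection{Bounds for eigenspaces}

\begin{proposition}\label{prop:dim}
There is a constant $D$ such that $\dim\pi^{L,\lambda}\le D$ for all irreducible $\pi$.
\end{proposition}

We use Kazhdan's lemma \cite{Ber}, \cite[Lemma 4.10]{BZ}. It states that a commutative unital subalgebra of $\End(\mathbb C^n)$ with $l\ge1$ generators has dimension at most $n^{2-2^{1-l}}$.

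\begin{proof}
The space $V=\pi^{L,\lambda}$ is finite-dimensional, because $\pi$ is admissible. Let $E=\int_J\psi_\lambda(j)^{-1}\pi(j)\,dj$ be the projector onto $V$, and put $T(g)=E\pi(g)|_V$. Since $\pi$ is irreducible, the operators $T(g)$ span $\End V$, by Burnside's theorem.

If $T(g)\ne0$, then $\psi_\lambda$ and $\psi_{g\lambda}$ agree on $\exp(L\cap gL)$. Thus $\lambda-g\lambda\in L^*+gL^*$, so $g(\lambda+L^*)$ meets $\lambda+L^*$. Lemmas~\ref{lem:conj} and~\ref{lem:rigid} give $g\in UMU$.

Let $A^\flat\subseteq A$ be the lattice obtained by evaluating cocharacters at $p$. It is cocompact in $Z_M(A)$. Hence $M=KA^\flat\Omega\exp(p^b\Lambda_0)$ for a finite set $\Omega\subseteq M$ independent of $\lambda$. The groups $U$ and $K$ commute with $E$. They have subgroups of bounded index that act on $V$ by scalars, namely $J$ and $K\cap\exp(p^b\Lambda_0)$. It follows that, for a constant $C_1$,
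\begin{equation}\label{eq:span}
(\dim V)^2\le C_1\dim\operatorname{span}\{T(a\omega):a\in A^\flat,\ \omega\in\Omega\}.
\end{equation}

For $g_1,g_2\in M$ we have
\begin{equation}\label{eq:product}
L=(L\cap g_1^{-1}L)+(L\cap g_2L)\ \Longrightarrow\ T(g_1)T(g_2)=T(g_1g_2).
\end{equation}
Indeed, by \eqref{eq:factor}, any $j\in J$ is a product $j_1j_2$ with $j_1\in\exp(L\cap g_1^{-1}L)$ and $j_2\in\exp(L\cap g_2L)$. Since $g_1$ and $g_2$ fix $\lambda$, we get $E\pi(g_1jg_2)E=\psi_\lambda(j)E\pi(g_1g_2)E$. Averaging against $\psi_\lambda^{-1}$ proves \eqref{eq:product}.

The weights $\beta$ of $A$ on $\fg$ cut $A^\flat$ into finitely many closed cones. On each cone, every $\log|\beta|$ is either non-negative or non-positive. By Gordan's lemma, each cone is generated as a monoid by finitely many elements $a_1,\dots,a_l$. We take the same $l\ge1$ for all cones. Choose a constant $t\geq 0$ with $\omega L\supseteq p^tL$ for all $\omega\in\Omega$.

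Let $a=\prod_ia_i^{n_i}$ with all $n_i\geq0$, and suppose $n_j\ge t$. Consider a graded piece $L_\beta$ of $L$. If $|\beta(a_j)|\le1$, then $L_\beta\subseteq a_j^{-1}L$. Otherwise $|\beta(a)|\ge p^t$, and then $L_\beta\subseteq p^taL\subseteq a\omega L$. So \eqref{eq:product} gives
\[
T(a_j)T(a\omega)=T(a_ja\omega).
\]
The same argument with $\omega=1$ and $t=0$ shows that the $T(a_j)$ commute. Let $\mathcal A$ be the unital algebra that they generate. Then every $T(a\omega)$ with $a$ in the cone lies in one of the spaces $\mathcal A\,T(a'\omega)$, where $a'=\prod_ia_i^{n'_i}$ with $0\le n'_i\le t$.

Now \eqref{eq:span} and Kazhdan's lemma give $(\dim V)^2\le C_2(\dim V)^{2-2^{1-l}}$ for a constant $C_2$. This bounds $\dim V$.
\end{proof}

\subsection{Bounds for equivariant functionals}

\begin{proposition}\label{prop:mult}
There is a constant $C$ such that $m(\pi,\chi)\le C$ for every
\begin{itemize}
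\item irreducible representation $\pi$ in which $(L,\lambda)$ occurs;
\item character $\chi$ of $H$ that is trivial on all pro-$p$ subgroups.
\end{itemize}
\end{proposition}

We first describe the double cosets that can contribute.

\begin{lemma}\label{lem:polar}
There are a compact set $\Omega\subseteq M$, elements $g_1,\dots,g_s\in G$ and split tori $A_1,\dots,A_s\subseteq M$ such that $\theta_k:=\theta_{g_k}$ normalizes $\bM$ and acts on $A_k$ by inversion, and
\[
\{g\in G:\theta_g\text{ normalizes }\bM\}=\bigcup_k\Omega A_kg_kH.
\]
\end{lemma}

\begin{proof}
The normalizer of $\bM$ in $\widetilde\bG$ has identity component $\bM$, and the element $\theta_g\in\widetilde G$ determines $gH$. By Lemma~\ref{lem:finite}(a), the left side is a finite union of double cosets $MgH$.

For each of them, apply the polar decomposition \cite[Theorem 1.1]{BO}, which holds over every non-Archimedean local field of characteristic different from $2$, including $\Q_2$. It writes $M$ as a finite union of sets $\Omega A'M^{\theta_g}$, where $\Omega$ is compact and $A'$ is a split torus inverted by $\theta_g$. Finally, $M^{\theta_g}g\subseteq gH$.
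\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mult}]
Put $V=\pi^{L,\lambda}$, let $\fh_k=g_k\fh$, and let $I=\{k:\theta_k\lambda+\lambda\in B\}$. For $\ell\in\Hom_H(\pi,\chi)$ put $\ell_k=\ell\circ\pi(g_k^{-1})$.

\smallskip
\textbf{Step 1: Support.}
Suppose that $\ell\circ\pi(g^{-1})$ is non-zero on $V$. This functional is invariant under the pro-$p$ group $\exp(L\cap g\fh)$, so $\psi_\lambda$ is trivial on that group. Equivalently, $\lambda\in L^*+(g\fh)^\perp$. Thus some $X\in\lambda+L^*$ satisfies $\theta_gX=-X$.

By Lemmas~\ref{lem:conj} and~\ref{lem:rigid}, there is $u\in U$ such that $\theta_{ug}$ normalizes $\bM$ and $\theta_{ug}\lambda+\lambda\in B$. By Lemma~\ref{lem:polar}, $ug\in\Omega A_kg_kH$ for some $k$. Then $\theta_{ug}$ and $\theta_k$ agree on $\fz$, so $k\in I$. We conclude that
\begin{equation}\label{eq:support}
g\in\bigcup_{k\in I}U\Omega A_kg_kH.
\end{equation}

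\smallskip
\textbf{Step 2: Adapted lattices.}
The involution $\theta_k$ permutes the $A_k$-weight spaces of the various $\fg_i$. So we can fix, independently of $\lambda$, $A_k$-graded lattices $\Lambda_{i,k}\subseteq\fg_i$ that are permuted by $\theta_k$. Put
\[
L_k^0=\Lambda_{0,k}\oplus\bigoplus_{i\ne0}p^{f_i}\Lambda_{i,k}.
\]
After scaling the $\Lambda_{i,k}$, we have $p^{t_0}L\subseteq L_k^0\subseteq L$ for a constant $t_0$. Let $k\in I$. Since $e$ is large, $|\alpha(\theta_k\lambda)|=|\alpha(\lambda)|$ for all weights $\alpha$. Hence $L_k^0$ is $\theta_k$-stable.

Put $L_k=p^tL_k^0$, where the constant $t\ge t_0$ is so large that
\[
\omega L_k\subseteq L\quad(\omega\in\Omega),\qquad\langle B,L_k\rangle\subseteq2\Z_p.
\]
The lattice $L_k$ is small, because $[L_k,L_k]\subseteq p^{2t+2}L\subseteq p^2L_k$. For $X\in L_k\cap\fh_k$ we have $2\langle\lambda,X\rangle=\langle\lambda+\theta_k\lambda,X\rangle$. So $\psi_\lambda$ is trivial on $\exp(L_k\cap\fh_k)$.

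The space $V_k=\pi^{L_k,\lambda}$ contains $\pi(\omega^{-1})V$ for all $\omega\in\Omega$. Also, $L_k\supseteq L(b',c')$ for some constants $b',c'$ satisfying \eqref{eq:bc}. By Proposition~\ref{prop:dim}, $\dim V_k$ is at most a constant $D'$.

\smallskip
\textbf{Step 3: Restriction to the spaces $V_k$ is injective.}
For $k\in I$ and $a\in A_k$, we claim that
\[
L_k=(L_k\cap\fh_k)+(L_k\cap aL_k).
\]
Let $X\in L_k$ have weight $\beta$. If $|\beta(a)|\ge1$, then $X\in aL_k$. Otherwise $\theta_kX\in aL_k$, since it has the opposite weight, and $X=(X+\theta_kX)-\theta_kX$. This proves the claim.

Now use \eqref{eq:factor}. Since $a$ fixes $\lambda$, we obtain
\[
\ell_k(\pi(j)\pi(a)v)=\psi_\lambda(j)\,\ell_k(\pi(a)v)\qquad(j\in\exp L_k,\ v\in V_k).
\]
Averaging gives $\ell_k(\pi(a)v)=\ell_k(E_k\pi(a)v)$, where $E_k$ is the projector onto $V_k$.

Suppose that $\ell_k|_{V_k}=0$ for all $k\in I$. Then $\ell_k$ vanishes on $\pi(a)V_k$ for all $a\in A_k$. Since $U$ stabilizes $V$, the functional $\ell\circ\pi(g^{-1})$ vanishes on $V$ for every $g$ as in \eqref{eq:support}. By Step~1 it vanishes on $V$ for all other $g$ as well. The translates of $V$ span $\pi$, so $\ell=0$. Therefore $m(\pi,\chi)\le sD'$.
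\end{proof}

\section{The Tame Case}\label{s:tame}

Now $F$ is any $p$-adic field with $p$ odd, and all reductive groups have rank at most $r$. In this section \emph{bounded} means bounded in terms of $r$ alone.

\subsection{Finite reductive groups}

Part (a) of the next lemma is close to \cite[Lemma 6.0.1]{AA2}, and part (b) is close to the main result of \cite{She}. We give proofs because we need a twist by a character, as well as uniformity in the form of the group.

\begin{lemma}\label{lem:finitegroups}
Let $\sG$ be a connected reductive group over $\F_q$, with $q$ odd, and let $\theta$ be an $\F_q$-involution of $\sG$. The following numbers are bounded:
\begin{enumerate}
\item[(a)] $|H^1(\theta,\sG(\F_q))|$;
\item[(b)] $\dim\Hom_{\sG^\theta(\F_q)}(\rho,\eta)$, where $\rho$ is an irreducible representation of $\sG(\F_q)$ and $\eta$ is a character with $\eta^2=1$.
\end{enumerate}
\end{lemma}

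\begin{proof}
(a) Over $\overline\F_q$, the semisimple automorphism $\theta$ stabilizes a Borel subgroup and a maximal torus $\sT$ in it. Moreover, $(\sT^\theta)^\circ$ is a maximal torus of $\sG^\theta$, and its centralizer in $\sG$ is $\sT$; see \cite[Theorem 7.5]{St} and \cite[Th\'eor\`eme 1.8]{DM}. The groups $\pi_0(\sT^\theta)$ and $H^1(\theta,\sT(\overline\F_q))$ are subquotients of $\sT(\overline\F_q)$ killed by $2$, so they have order at most $2^r$. By the conjugacy of maximal tori, every component of $\sG^\theta$ meets the normalizer of $\sT$. Hence $|\pi_0(\sG^\theta)|\le2^r|W|$.

For any cocycle $x$, the involution $\Int(x)\theta$ also stabilizes a Borel pair. So $x$ is geometrically cohomologous to an element of $\sT$, and there are at most $2^r$ geometric classes. The stabilizer of $x$ is $\sG^{\Int(x)\theta}$. By Lang's theorem, each geometric class contains at most $2^r|W|$ rational classes.

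(b) We may assume $\theta\ne1$. For a virtual character $f$ of $\sG(\F_q)$, let $m(f)$ be the inner product of $f|_{\sG^\theta(\F_q)}$ with $\eta$. Let $R$ be a Deligne--Lusztig character attached to a rational maximal torus $\sT$. Lusztig's formula \cite[Theorem 3.3]{Lus}, in the twisted form \cite[Theorem 3.11]{HL}, writes $m(R)$ as a sum of signs indexed by a subset of
\[
\sT(\F_q)\backslash\{g\in\sG(\F_q):\theta_g(\sT)=\sT\}/\sG^\theta(\F_q).
\]
If this set is non-empty, we may assume that $\sT$ is $\theta$-stable. Then each $g\theta(g)^{-1}$ normalizes $\sT$, and \eqref{eq:twist} gives $|m(R)|\le2^r|W|$.

Let $R_1,\dots,R_n$ be the Deligne--Lusztig characters in the geometric conjugacy class attached to $\rho$, and let $\mathcal E$ be the set of their irreducible constituents. We have $n\le|W|^2$. By \cite[6.3, 6.8, 7.5]{DL}, $\langle R_i,R_i\rangle\le|W|$, and $\sum_{\sigma\in\mathcal E}\sigma(1)\sigma$ is a rational linear combination of the $R_i$. In particular, the system
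\[
\sum_ix_i\langle R_i,\sigma\rangle\ge1\qquad(\sigma\in\mathcal E)
\]
has a rational solution. Its matrix has bounded size and bounded integer entries, so only finitely many systems arise for a given $r$. We may therefore take the $x_i$ to be bounded. Since $m(\sigma)\ge0$ for all $\sigma\in\mathcal E$, we get $m(\rho)\le\sum_ix_i\,m(R_i)$, which is bounded.
\end{proof}

\subsection{Double coset counts}

Let $Z$ be the center of $G$. Let $G^1$ be the common kernel of the absolute values of the rational characters of $G$. The degree $n_G$ of the isogeny $Z(\bG)^\circ\to\bG/\bG_{\mathrm{der}}$ is bounded, and the $n_G$-th power map of the target factors through this isogeny. Hence
\begin{equation}\label{eq:power}
g^{n_G}\in ZG^1\qquad(g\in G).
\end{equation}

\begin{lemma}\label{lem:stabilizer}
Let $y$ be a point of the reduced building of $G$, with stabilizer $G_y$ and parahoric subgroup $G_{y,0}$. Then $[G_y:ZG_{y,0}]$ is bounded. If $\theta$ fixes $y$, then $|H^1(\theta,G_y)|$ is bounded.
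\end{lemma}

\begin{proof}
The Kottwitz homomorphism embeds $G_y/G_{y,0}$ in the inertia coinvariants of the algebraic fundamental group of $\bG$, and it sends $G^1$ into the torsion subgroup \cite{KP}. These coinvariants form a quotient of $\Z^r$, and their torsion is bounded by Lemma~\ref{lem:finite}(b). By \eqref{eq:power}, $G_y/ZG_{y,0}$ is therefore an abelian group of bounded exponent with at most $r$ generators.

For the second claim, apply \eqref{eq:devissage} to $G_y\supseteq G_{y,0}\supseteq G_{y,0+}$. The first quotient is abelian with at most $r$ generators, and the last group is pro-$p$. The middle quotient is the group of points of a connected reductive group over the residue field. Each twisted involution $\Int(x)\theta$ fixes $y$, so it acts algebraically on this reductive group. Thus Lemma~\ref{lem:finitegroups}(a) applies.
\end{proof}

\begin{lemma}\label{lem:parabolic}
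For every parabolic subgroup $P\subseteq G$, the number $|P\backslash G/H|$ is bounded. So is $|H^1(\theta,G)|$.
\end{lemma}

\begin{proof}
We may take $P$ minimal. Every minimal parabolic subgroup contains a $\theta$-stable maximal split torus \cite[\S2]{HW}. Choose one, $A\subseteq P$, and let $N$ and $M_0$ be its normalizer and centralizer. The reduced building of $M_0$ is a point. By \eqref{eq:twist} and Lemma~\ref{lem:stabilizer}, the cocycles in $N$ form a bounded number of $M_0$-classes.

Each double coset $PgH$ has a representative $g$ for which $g^{-1}Ag$ is $\theta$-stable, that is, $g\theta(g)^{-1}\in N$. This proves the first claim. If $x\in G$ is a cocycle, then $\Int(x)\theta$ stabilizes some $gAg^{-1}$, and so $g^{-1}x\theta(g)\in N$. This proves the second.
\end{proof}

\subsection{Mackey's decomposition}

\begin{proposition}\label{prop:cusp}
Assume \eqref{T}. Then $m(\pi,\chi)$ is bounded for irreducible supercuspidal $\pi$ and unramified $\chi$.
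\end{proposition}

Here are the results that the proof quotes. Under \eqref{T}, the representation $\pi$ arises from Yu's construction \cite[Theorem 8.1]{Fin}. Thus $\pi=\ind_K^G\kappa$, where $K\supseteq Z$ is open and compact modulo $Z$, and
\begin{equation}\label{eq:mackey}
m(\pi,\chi)=\sum_{g\in K\backslash G/H}\dim\Hom_{K\cap gHg^{-1}}\bigl(\kappa,\chi\circ\Int(g^{-1})\bigr).
\end{equation}
Suppose that $\theta\ne1$, $\chi=1$ and $m(\pi,1)\ne0$. We use \cite[Propositions 5.7, 5.10, 5.20 and Theorem 5.26]{HM}. After conjugating the Yu datum, we may assume that $\theta$ stabilizes its smallest twisted Levi subgroup $\bG^0$ and fixes its point $y$ in the reduced building of $G^0$. Put $K^0=G^0_y$, so that $Z\subseteq K^0\subseteq K$. Then:
\begin{enumerate}
\item[(HM1)] Each double coset that contributes to \eqref{eq:mackey} contains an element $g$ with $g\theta(g)^{-1}\in K^0$.
\item[(HM2)] Each non-zero term equals $\dim\Hom_{(K^0)^{\theta'}}(\rho,\eta)$. Here $\theta'$ is an involution of $\bG^0$ fixing $y$, $\rho$ is an irreducible representation of $K^0/G^0_{y,0+}$, and $\eta^2=1$.
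\end{enumerate}

In \cite{HM}, the first statement is phrased for the automorphisms $\theta_g$. These determine $g\theta(g)^{-1}$ modulo $Z\subseteq K^0$, so the two forms agree. In the second statement, we have absorbed into $\eta$ the quasicharacters of a $\theta'$-symmetric datum, which are quadratic on $(K^0)^{\theta'}$. The standing Hypothesis C of \cite{HM} holds by \cite[\S3.5]{Kal}, because $p\nmid|W|$ implies $p\nmid|\pi_1(\bG_{\mathrm{der}})|$. The constant corrected in \cite[\S3.1]{HL} is not used here.

\begin{proof}[Proof of Proposition~\ref{prop:cusp}]
The case $\theta=1$ is trivial. First let $\chi=1$. By (HM1), there are at most $|H^1(\theta,K^0)|$ non-zero terms in \eqref{eq:mackey}. This number is bounded by Lemma~\ref{lem:stabilizer}.

Consider a term as in (HM2), and write $G^0_{y,0}/G^0_{y,0+}=\sG(\F_q)$. The restriction of $\rho$ to $G^0_{y,0}$ has bounded length, again by Lemma~\ref{lem:stabilizer}. The map $(G^0_{y,0})^{\theta'}\to\sG^{\theta'}(\F_q)$ is onto, because $H^1(\theta',G^0_{y,0+})$ is trivial. The character $\eta$ is trivial on its pro-$p$ kernel. So Lemma~\ref{lem:finitegroups}(b) bounds the term.

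Now let $\chi$ be unramified. Use a bar for images in the lattice $G/G^1$, written additively. If $h\in H$, then $n_G\bar h=\bar z$ for some $z\in Z$, by \eqref{eq:power}. Hence $2n_G\bar h=\overline{z\theta(z)}$, and
\[
[\overline H:\overline{Z\cap H}]\le(2n_G)^r.
\]
For each $g$, the group $H\cap g^{-1}Kg$ meets $G^1$ in a compact group. So on $H\cap g^{-1}Kg$, the character $\chi$ agrees with a character $\nu_g$ of $G/G^1$. All the $\nu_g$ agree with $\chi$ on $Z\cap H$, and only their restrictions to $H$ matter. We may therefore take them from a set $\mathcal N$ of at most $(2n_G)^r$ characters. Comparing \eqref{eq:mackey} term by term gives
\[
m(\pi,\chi)\le\sum_{\nu\in\mathcal N}m(\pi\otimes\nu^{-1},1).
\]
The right side is bounded by the first case.
\end{proof}

\section{Proof of Main Results}\label{s:main}

\subsection{Bounds over local fields}\label{ss:local}

\begin{theorem}\label{thm:fixed}
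Let $F$ be any $p$-adic field, $\bG$ a connected reductive $F$-group and $\theta$ an involution of $\bG$. There is a constant $C(\bG,\theta)$ such that $m(\pi,\chi)\le C(\bG,\theta)$ for every
\begin{itemize}
\item irreducible representation $\pi$ of $G$;
\item character $\chi$ of $H$ that is trivial on all pro-$p$ subgroups.
\end{itemize}
\end{theorem}

\begin{proof}
Restrict scalars to $\Q_p$, and suppose that $m(\pi_n,\chi_n)\ge n$ for all $n$. Along a subsequence, Proposition~\ref{prop:exist} supplies $\bM$, $b$, $c$ and $\lambda_n$. Increasing $b$ by a constant preserves its conclusion for large $n$, so we may assume \eqref{eq:bc}. Since $e(\lambda_n)\to\infty$, Proposition~\ref{prop:mult} bounds $m(\pi_n,\chi_n)$ for large $n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:intro}]
Suppose that $\pi_n$ violates the statement with $D=n$. Argue as in the preceding proof, with Proposition~\ref{prop:dim} in place of Proposition~\ref{prop:mult}.
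\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume $r\ge1$.

\textbf{Part (ii).}
If $p>r+1$, then $p$ is odd and $\mathrm{GL}_r(\Z)$ has no element of order $p$. So $p\nmid|W|$, and every maximal torus splits over a tame extension. It is therefore enough to work under \eqref{T}. This condition passes to Levi subgroups.

Write $\pi$ as a quotient of a parabolically induced representation $i_P^G\sigma$, where $\sigma$ is an irreducible supercuspidal representation of a Levi factor $M$ of $P$. The restriction of $i_P^G\sigma$ to $H$ has a filtration indexed by $P\backslash G/H$. By \cite[Proposition 4.1 and Corollary 5.2]{Off}, a graded piece carries no non-zero $(H,\chi)$-equivariant functional unless its double coset has a representative $g$ with $\theta_g(M)=M$. In that case the space of such functionals is $\Hom_{M^{\theta_g}}(\sigma,\chi_g)$, where $\chi_g$ is the product of $\chi\circ\Int(g^{-1})$ and a positive character. In particular, $\chi_g$ is unramified, and
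\[
m(\pi,\chi)\le\sum_g\dim\Hom_{M^{\theta_g}}(\sigma,\chi_g).
\]
Lemma~\ref{lem:parabolic} bounds the number of terms, and Proposition~\ref{prop:cusp} bounds each term. Both bounds depend only on $r$.

\textbf{Part (i).}
By part (ii), we may assume $p\le r+1$. There are finitely many $p$-adic fields of a given degree with $p\le r+1$. Over each of them there are finitely many pairs $(\bG,\theta)$ of rank at most $r$, by Lemma~\ref{lem:finite}(c). Take the largest of the constants that Theorem~\ref{thm:fixed} gives for these pairs.
\end{proof}

\begin{remark}
Theorem~\ref{thm:B} also bounds the multiplicities in $C^\infty(\mathbf X(F))$, where $\mathbf X=\bG/\bG^\theta$. Indeed, $\mathbf X(F)$ is a union of at most $|H^1(\theta,G)|$ open orbits of the form $G/G^{\theta'}$. For odd $p$, this number is bounded in terms of $r$ by Lemma~\ref{lem:parabolic}. For $p=2$, it is bounded in terms of $r$ and $[F:\Q_2]$ by Lemma~\ref{lem:finite}.
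\end{remark}

\begin{example}\label{ex:dyadic}
Let $G=\mathrm{SL}_2(F)$ and $\theta=\Int(\operatorname{diag}(1,-1))$, so that $H$ is the diagonal torus. Let $\pi$ be the representation normalizedly induced from the trivial character of a Borel subgroup. It is irreducible.

The set $\mathbb P^1(F)\setminus\{0,\infty\}$ consists of $|F^\times/F^{\times2}|$ open $H$-orbits, each with stabilizer $\{\pm1\}$. So the sections compactly supported on this set carry $|F^\times/F^{\times2}|$ independent $H$-invariant functionals. The quotient of $\pi$ by these sections is a sum of two non-trivial characters of the abelian group $H$. Hence every such functional extends uniquely to an invariant functional on $\pi$. For $p=2$ this gives
\[
m(\pi,1)=|F^\times/F^{\times2}|=2^{[F:\Q_2]+2}.
\]
Thus no bound in terms of the rank and the residue degree exists for $p=2$. In particular, the conjecture stated in \cite[\S1.1]{Dag} for all local fields has to exclude dyadic fields of unbounded degree.
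\end{example}

\subsection{Global bounds}\label{ss:global}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $v$ lies above $p$, then $[k_v:\Q_p]\le[k:\Q]\le d$. The rank is unchanged by base change. Apply Theorem~\ref{thm:B}(i) to $\bG_{k_v}$.
\end{proof}

\end{document}
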